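\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Bn}{\mathbb{B}^n}
\newcommand{\Hc}{\mathcal{H}_\infty}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{ex}[thm]{Example}
\newtheorem{q}[thm]{Question}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{Densities that come from quasiconformal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $A_1$ weight on $\Rn$ is comparable to the Jacobian of a quasiconformal map if its level sets decay in the Hausdorff content of some dimension $s<n$. Bishop's example rules out $s=n$. In particular, every Riesz potential is comparable to such a Jacobian, which answers a question of Kovalev, Maldonado and Wu. We also characterise, by the dimension of the boundary, the increasing densities of John type on the unit ball that come from quasiconformal maps.
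\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $n\ge2$ and let $\rho$ be a positive continuous function, a \emph{density}, on a domain $\Omega\subset\Rn$. It induces the metric
\[d_\rho(x,y)=\inf_\gamma\int_\gamma\rho(z)\,|dz|,\]
where $\gamma$ runs over the curves from $x$ to $y$ in $\Omega$. The points added in completing $(\Omega,d_\rho)$ form the boundary $\partial_\rho\Omega$. Kl\'en and Suomala \cite{KS} showed how the dimensions of this boundary depend on the growth of $\rho$.

The model for a density is $|F'|$ for a conformal map $F$ and, more generally, an average of $J_F^{1/n}$ for a quasiconformal one. The conformal densities of Bonk, Koskela and Rohde \cite{BKR} axiomatise this situation; see also \cite{BHR}. We study the converse problem: which densities actually come from maps? Call a weight $w$ on $\Rn$ a \emph{quasiconformal Jacobian} if there are a quasiconformal $F\colon\Rn\to\Rn$ and a constant $C$ with
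\[C^{-1}w\le J_F\le Cw\quad\text{almost everywhere.}\]
To describe these weights is the quasiconformal Jacobian problem of David and Semmes \cite{DS}; see the survey \cite{BHS1}.

Two natural conditions are known to be insufficient. Semmes \cite{Se} and Laakso \cite{La} ruled out the strong $A_\infty$ condition, and Bishop \cite{Bi} found an $A_1$ weight in the plane that is not a quasiconformal Jacobian. In the positive direction, Bonk, Heinonen and Saksman \cite{BHS2} treated exponentials of logarithmic potentials of small measures. Kovalev and Maldonado \cite{KM} treated $n$-th powers of Riesz potentials with kernel $|x|^{-\alpha}$, $\alpha<1$; see \cite{KMW} for an extension. These potentials are infinite only on sets of dimension less than one.

A simple example shows why larger sets are harder. If $\rho(x)=\dist(x,E)^\beta$ with $\beta<0$, then a map realising $\rho$ has to make every curve in $E$ infinitely long. David and Toro \cite{DT} constructed such snowflake maps when $E$ is a hyperplane and $\beta$ is close to $0$. A general weight, however, may blow up on a dense union of hypersurfaces, at a rate that varies with the point and the scale. Our main result allows all this.

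A \emph{weight} will be a lower semicontinuous, locally integrable function $w\colon\Rn\to(0,\infty]$. For a ball $B$ of radius $r_B$ we put $w_B=\inf_Bw$. We write $\Hc^s$ for the $s$-dimensional Hausdorff content.

\begin{thm}\label{thm:main}
Let $0<s<n$, $a>0$ and $K\ge1$. Suppose that a weight $w$ satisfies
\begin{gather}
\int_Bw\le K|B|\,w_B,\label{A1}\\
\Hc^s\big(\{x\in B: w(x)>\lambda w_B\}\big)\le K\lambda^{-a}r_B^s\label{C}
\end{gather}
for all balls $B$ and all $\lambda\ge1$. Then $w$ is a quasiconformal Jacobian. The dilatation of the map and the comparison constant depend only on $n$, $s$, $a$ and $K$.
\end{thm}

Condition \eqref{A1} is the $A_1$ condition, and it implies \eqref{C} for $s=n$. By Bishop's example, the theorem is therefore false for $s=n=2$. No smallness is required of $K$ or of $1/a$.

Kovalev, Maldonado and Wu \cite[Section 2]{KMW} asked whether Riesz potentials are quasiconformal Jacobians. The case $p=1$ of the next result answers this.

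\begin{thm}\label{thm:riesz}
Let $0<\alpha<n$, and let $\mu\neq0$ be a positive Radon measure whose potential $v(x)=\int|x-y|^{-\alpha}\,d\mu(y)$ is not identically infinite. Then $v^p$ is a quasiconformal Jacobian for all $0<p<n/\alpha$, with constants depending only on $n$, $\alpha$ and $p$.
\end{thm}

A point mass shows that the range of $p$ is the largest possible. The following consequence was obtained in \cite{KM} for sets of dimension less than one.

\begin{cor}\label{cor:infty}
For every set $E\subset\Rn$ of Hausdorff dimension less than $n$, there is a quasiconformal map $F\colon\Rn\to\Rn$ such that
\[\lim_{y\to x}\frac{|F(y)-F(x)|}{|y-x|}=\infty\quad\text{for all }x\in E.\]
\end{cor}

We now return to the unit ball, and write $d(x)=1-|x|$. A density on $\Bn$ is \emph{conformal} if for some $C$, all $x\in\Bn$ and all $r>0$,
\begin{gather}
C^{-1}\le\rho(y)/\rho(x)\le C\quad\text{when }|y-x|\le d(x)/2,\label{HI}\\
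\int_{\{y\,:\,d_\rho(x,y)<r\}}\rho^n\le Cr^n.\label{VG}
\end{gather}
We consider densities that essentially increase along the radii, at a uniformly integrable rate: for some $0<b<1$,
\begin{equation}\label{R}
C^{-1}\le\frac{\rho((1-t)\zeta)}{\rho((1-r)\zeta)}\le C\Big(\frac rt\Big)^b\quad\text{for }\zeta\in S^{n-1}\text{ and }0<t\le r\le1.
\end{equation}
For such densities, the dimension of the boundary is the only obstruction.

\begin{thm}\label{thm:ball}
For a density $\rho$ on $\Bn$ satisfying \eqref{HI} and \eqref{R}, the following are equivalent.
\begin{enumerate}
\item $\rho$ is a conformal density.
\item The Assouad dimension of $(\partial_\rho\Bn,d_\rho)$ is less than $n$.
\item There is a quasiconformal $F\colon\Rn\to\Rn$ with $J_F\approx\rho^n$ almost everywhere in $\Bn$ and $|F(x)-F(y)|\approx d_\rho(x,y)$ for $x,y\in\Bn$.
\end{enumerate}
\end{thm}

For $n=2$, this is closely related to the theorem of Herron and Meyer \cite{HM} that a metric quasicircle is bi-Lipschitz equivalent to a planar one exactly when its Assouad dimension is less than two.

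The core of the proof is in Section \ref{sec:expand}, where we expand a possibly dense open set of small content by a fixed factor in every direction. We do this by perturbations on finer and finer scales, in the tradition of Nash \cite{Na} and Kuiper \cite{Ku}. A point may be affected by infinitely many of them. To keep the derivative under control, we adapt the shape of each perturbation to a logarithmic determinant barrier, a device borrowed from convex optimisation \cite{NN}. This construction realises small powers of $w$. In Section \ref{sec:weights} we reach $w$ itself by composing boundedly many such maps, somewhat as with the flows of \cite{BHS2}. Section \ref{sec:conf} treats conformal densities, and Section \ref{sec:further} collects examples and questions.

\section{Notation}\label{sec:notation}

Balls are open, $|E|$ is Lebesgue measure, and $\Hc^s(E)$ is the infimum of $\sum r_i^s$ over the covers of $E$ by balls of radii $r_i$. Comparing volumes shows that $\Hc^s(B)=r_B^s$ for $s\le n$. The Assouad dimension of a metric space is the infimum of those $t$ for which there is a $C$ such that a set of diameter $D$ contains at most $C\varepsilon^{-t}$ points at mutual distances at least $\varepsilon D$, for all $0<\varepsilon\le1$.

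For matrices, $|X|$ is the operator norm, and a scalar stands for that multiple of the identity. Symmetric matrices are ordered as quadratic forms, and $\lambda_1(G)$ is the least eigenvalue of $G$. The pull-back of a matrix field is $g^*G=Dg^{\mathsf T}(G\circ g)Dg$. For $I\subset\{1,\dots,n\}$, we let $\R^I$ be the span of the basis vectors $e_i$, $i\in I$.

Quasiconformal maps of $\Rn$ are quasisymmetric, quantitatively. Hence
\begin{equation}\label{qs}
(\diam F(B))^n\approx\int_BJ_F,\qquad|F(x)-F(y)|\approx\diam F(B(x,|x-y|)),
\end{equation}
where $B$ is a ball or a cube. For this and other basic properties of these maps, see \cite{He,IM}. We also use the reverse H\"older inequality \cite[Chapter V]{St}: if \eqref{A1} holds, then there are $q>1$ and $C$, depending only on $n$ and $K$, such that
\begin{equation}\label{RH}
\int_Bw^q\le C|B|\,w_B^q.
\end{equation}

\begin{definition}
Let $U'\subset U\subsetneq\Rn$ be open. We say that $U'$ is \emph{$\delta$-small in $U$} if $\Hc^s(U'\cap B)\le\delta r_B^s$ for every ball $B$ that meets $\Rn\setminus U$.
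\end{definition}

We will cover open sets by ellipsoids. Let $|\cdot|_x$, $x\in U$, be a continuous family of inner product norms, and put $E(x,t)=\{y:|y-x|_x<t\}$. Suppose that $E(x,100R)\subset U$, and that $\frac12|\cdot|_x\le|\cdot|_y\le2|\cdot|_x$ for $y\in E(x,100R)$. Take a maximal set of centres $c$ for which the sets $E(c,R/4)$ are disjoint. Then the sets $E(c,R)$ cover $U$. We call the sets $E(c,6R)$ \emph{cells}. By volume comparison, each cell meets boundedly many others. So the cells form a locally finite family in $U$, and we can give them colours $1,\dots,N$, where $N=N(n)$, so that cells of equal colour are disjoint.

In Sections \ref{sec:lemmas} and \ref{sec:expand}, we fix $0<s<n$, put $\bar s=(s+n)/2$, and fix an integer $m$ with
\begin{equation}\label{m}
m\bar s\ge(m+27N+5)s+1.
\end{equation}
All remaining parameters are powers of one large integer $M=M(n,s)$:
\begin{equation}\label{param}
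\begin{gathered}
L=M^m,\qquad\tau=M^{-6N-1},\qquad\Gamma=\tau^{-2},\qquad\kappa_b=\tau M^{3(b-N)}\quad(0\le b\le N),\\
h=\kappa_0^2=M\tau^3,\qquad R=LM/h,\qquad T=RM/\kappa_0=M^{m+27N+5}.
\end{gathered}
\end{equation}
Note that $T\ge\Gamma^{3/2}$. The constants in $O(\cdot)$ depend on $n$, $s$ and $m$, but \emph{not on $M$}. The symbol $o(1)$ refers to $M\to\infty$, uniformly in all other data.

\section{Preliminary lemmas}\label{sec:lemmas}

The first lemma is well known.

\begin{lemma}\label{lem:limit}
If the weights $w_j$ are quasiconformal Jacobians with uniform constants and converge in $L^1_{\mathrm{loc}}$ to a weight $w$, then $w$ is a quasiconformal Jacobian with the same constants.
\end{lemma}

\begin{proof}
Normalise the corresponding maps by $F_j(0)=0$. By \eqref{qs}, $\diam F_j(\Bn)$ is bounded away from $0$ and $\infty$. So a subsequence converges locally uniformly to a quasiconformal map $F$, and along it $J_{F_j}\to J_F$ weakly as measures.
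\end{proof}

Next we insert intermediate sets between $U$ and a very small subset. The argument is the usual weak type estimate for a maximal function, with content in place of measure; compare \cite{OV}.

\begin{lemma}\label{lem:chain}
There is $C_0=C_0(n)$ with the following property. If $0<\delta<1$, $k\ge1$, and $U'$ is $(\delta/C_0)^k$-small in $U$, then there are open sets $U=V_0\supset V_1\supset\dots\supset V_k=U'$, each $\delta$-small in the preceding one.
\end{lemma}

\begin{proof}
Suppose that $U'$ is $\varepsilon$-small in $U$, where $\varepsilon\le3^{-n}\delta$. Call a ball $B$ heavy if $\Hc^s(U'\cap B)>\delta r_B^s$, and let $V$ be the union of the heavy balls. Then $U'\subset V\subset U$, and $U'$ is $\delta$-small in $V$. By induction on $k$, it is enough to show that $V$ is $(C_0\varepsilon/\delta)$-small in $U$.

Let $B_0$ be a ball of radius $r_0$ that meets $\Rn\setminus U$. Cover $U'\cap3B_0$ by balls $B_i=B(y_i,r_i)$ with $\sum r_i^s\le2\varepsilon(3r_0)^s$, and let $\mu$ have mass $r_i^s$ at each $y_i$. A heavy ball $B$ that meets $B_0$ has $r_B<r_0$, since otherwise $3B$ meets $\Rn\setminus U$ and $\delta<3^s\varepsilon$. Thus $B\subset3B_0$. If $B$ meets some $B_i$ with $r_i\ge r_B$, then $B\subset3B_i$. If it does not, then $\mu(2B)>\delta r_B^s$. The $5r$-covering theorem now gives $\Hc^s(V\cap B_0)\le(3^s+10^s/\delta)\sum r_i^s$.
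\end{proof}

The last lemma produces a vector field with positive divergence on a sparse set, and almost nonnegative divergence elsewhere. We are not allowed to use the components $u_i$ with $i\in I$, but we may first shear the set slightly in those directions.

\begin{lemma}\label{lem:shear}
Let $I\subset\{2,\dots,n\}$ and $\kappa_0\le\kappa\le\tau$. Let $Z_0,\dots,Z_{m-1}\subset B(0,2R)$ be sets such that, for all $z$ and $l$,
\begin{equation}\label{thin}
Z_l\cap B(z,M^{l+1})\text{ can be covered by $O(M^{\bar s})$ balls of radius }M^l.
\end{equation}
Then there are smooth maps $\psi\colon\R\to\R^I$ and $u\colon\Rn\to\Rn$, with $u_i=0$ for $i\in I$, such that
\begin{enumerate}
\item $\psi=O(L)$ and $\psi',\psi''=O(\kappa)$;
\item $u_1=O(LM/\kappa)$ and $Du_1,D^2u_1=O(M^2/\kappa)$;
\item $u_i=O(L)$ and $Du_i,D^2u_i=O(M)$ for $i\neq1$;
\item $\dv u\ge-o(1)$ everywhere, and $(\dv u)(z+\psi(z_1))\ge1-o(1)$ for $z\in\bigcup_lZ_l$.
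\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth $\varphi\colon\R\to[0,1]$ that is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. Let the vectors $v_{l,j}$ be independent and uniformly distributed in $[-1,1]^I$, and put
\[\psi_l(t)=M^{l+1}\sum_{j\in\mathbb Z}\varphi\Big(\frac{\kappa t}{M^{l+1}}-j\Big)v_{l,j},\qquad\psi=\sum_{l=0}^{m-1}\psi_l,\qquad S(z)=z+\psi(z_1).\]
If $I=\emptyset$, this means $\psi=0$. Claim (1) always holds, and $S$ is $2$-bi-Lipschitz.

Fix $l$, and let $W$ be the $4M^l$-neighbourhood of $Z_l$. Consider the box $\Pi=\prod_i[0,\ell_i]$ of dimension $n-\#I$, where $\ell_1=M^{l+2}/\kappa$, $\ell_i=0$ for $i\in I$, and $\ell_i=M^{l+1}$ otherwise. Let $\xi(z)$ be the proportion of $z+\Pi$ that lies in $S(W)$.

Condition on all $\psi_{l'}$ with $l'\ne l$, and put $\tilde S(z)=S(z)-\psi_l(z_1)$. A point $y$ lies in $S(W)$ exactly when $y-\psi_l(y_1)\in\tilde S(W)$. The law of $\psi_l(y_1)$ is at most $O(1)$ times the uniform distribution on $[-2M^{l+1},2M^{l+1}]^I$. Hence the conditional mean of $\xi(z)$ is at most $O(1)$ times the density of $\tilde S(W)$ in an $n$-dimensional box with all sides at least $M^{l+1}$. Since $\tilde S$ is $2$-bi-Lipschitz, \eqref{thin} shows that this density is $O(M^{\bar s-n})$.

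Moreover, $\xi(z)$ depends on at most $M+3$ of the $v_{l,j}$, and changing one of them changes $\xi(z)$ by at most $2/M$. By McDiarmid's bounded differences inequality \cite{Mc}, $\xi(z)$ exceeds its conditional mean by $t$ with probability at most $\exp(-t^2M^2/(2M+6))$. Take $t=M^{-1/4}$. Only $M^{O(1)}$ points $z\in n^{-1}\mathbb Z^n$ can have $\xi(z)\neq0$. So we may fix $\psi$ such that $\xi=o(1)$ on $n^{-1}\mathbb Z^n$, for every $l$.

Choose a smooth $\chi_l\colon\Rn\to[0,1]$ that equals $1$ on $S(Z_l)$, is supported in the $M^l$-neighbourhood of $S(Z_l)$, and has $D^j\chi_l=O(M^{-lj})$ for $j=1,2$. The unit neighbourhood of its support lies in $S(W)$. Thus the mean of $\chi_l$ over \emph{every} translate of $\Pi$ is $o(1)$. For $i\notin I$, define
\[\mathcal A_i\chi(z)=\frac1{\ell_i}\int_0^{\ell_i}\chi(z+te_i)\,dt,\qquad\mathcal K_i\chi(z)=-\int_0^{\ell_i}\Big(1-\frac t{\ell_i}\Big)\chi(z+te_i)\,dt,\]
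so that $\partial_i\mathcal K_i\chi=\chi-\mathcal A_i\chi$. Put $u^l_i=\mathcal K_i\prod_{j<i,\,j\notin I}\mathcal A_j\chi_l$ for $i\notin I$, and $u^l_i=0$ for $i\in I$. Then $D^ju^l_i=O(\ell_iM^{-lj})$ for $j=0,1,2$, and the divergence telescopes:
\[\dv u^l=\chi_l-\prod_{j\notin I}\mathcal A_j\chi_l\ge\chi_l-o(1).\]
The field $u=\sum_lu^l$ satisfies (2)--(4).
\end{proof}

\section{Expanding sets of small content}\label{sec:expand}

Let $U\subsetneq\Rn$ be open and $d(x)=\dist(x,\Rn\setminus U)$. A smooth field $G$ of symmetric matrices is \emph{admissible on $U$} if
\[2\le G\le\Gamma/2\quad\text{and}\quad|DG|\le1/d\quad\text{on }U.\]

\begin{prop}\label{prop:level}
There is $\delta=\delta(n,s)\in(0,1)$ with the following property. If $U'$ is $\delta$-small in $U$ and $G$ is admissible on $U$, then there is a sense-preserving $\Gamma$-bi-Lipschitz homeomorphism $g$ of $\Rn$, equal to the identity outside $U$ and smooth on $U'$, such that $\frac12g^*G$ is admissible on $U'$.
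\end{prop}

The map $g$ will be an infinite composition. Throughout, the pulled-back field stays between the fixed ceiling $\Gamma$ and a floor $f\ge1$ that never decreases. The aim is to lift the floor to $4$ on $U'$. Each step lowers a positive barrier function at the points near which $U'$ is concentrated, and raises it only by a much smaller amount elsewhere. So a point cannot get deep into $U'$ while the floor is low.

\subsection*{The barrier}

A \emph{state} is a pair $\sigma=(G,f)$ of a symmetric matrix and a number with $1\le f<G<\Gamma$. We associate with it
\begin{gather*}
P=G-f,\qquad Q=\Gamma-G,\qquad A=(P^{-1}+Q^{-1})^{-1},\\
\Psi(\sigma)=\log\frac{\Gamma^n\det G}{\det P\,\det Q}>0.
\end{gather*}
Note that $A\le P\le G$ and $A\le Q$. Given a reference state $\sigma_*=(G_*,f_*)$, we write $\hat G=A_*^{-1/2}GA_*^{-1/2}$, and similarly for $P$ and $Q$. The \emph{deviation} of $\sigma$ from $\sigma_*$ is
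\[\Delta(\sigma_*,\sigma)=|\hat G-\hat G_*|+|f-f_*|/\lambda_1(P_*).\]
If it is at most $\varepsilon<1$, then each of $G$, $P$, $Q$, $A$ lies between $1-\varepsilon$ and $1+\varepsilon$ times its value at $\sigma_*$. In particular, small deviations are symmetric and obey the triangle inequality, up to constant factors.

Suppose now that $f_*\le5$ and $\lambda_1(G_*)\le2f_*$. Rotate the coordinates so that $G_*$ is diagonal, with entries $\gamma_1\le\dots\le\gamma_n$. Then $A_*$ is diagonal too. Put
\begin{equation}\label{free}
I=\Big\{i:\frac1{2\tau}\le\gamma_i\le\frac4\tau\Big\},\qquad c_i=\frac{\gamma_i-f_*\Gamma/\gamma_i}{\Gamma-f_*}.
\end{equation}
The directions in $I$ are far from both the floor and the ceiling. Since $\Gamma=\tau^{-2}$ and $\gamma_1\le2f_*\le10$, we have $1\notin I$ and
\begin{equation}\label{ci}
\begin{gathered}
|c_1|\ge\tfrac14,\qquad|c_i|\ge\tau\quad\text{for }i\notin I,\\
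(\hat G_*)_{ii}\le2\quad\text{and}\quad(A_*^{-1})_{ii}\le4\tau\quad\text{for }i\in I.
\end{gathered}
\end{equation}
For a matrix $X$, define $\sigma^X=(G^X,f)$ by $\hat G^X=(1+X)^{\mathsf T}\hat G(1+X)$. This is the pull-back by a map whose derivative is $1+X$ in the coordinates $A_*^{1/2}x$.

\begin{lemma}\label{lem:barrier}
Let $\sigma_*$ be as above, $\Delta(\sigma_*,\sigma)\le\varepsilon$ and $Y=\hat G_*X$. If $\varepsilon$ and $|Y|$ are less than a small constant depending on $n$, then $\sigma^X$ is a state, and the following hold.
\begin{enumerate}
\item $\hat G^X$ is an $O(1)$-Lipschitz function of $(\hat G,Y)$.
\item $\Psi(\sigma^X)-\Psi(\sigma)=2\sum_ic_iY_{ii}+O\big((\varepsilon+|Y|)|Y|\big)$.
\item If $X=\xi e_1^{\mathsf T}$ with $\xi\in\R^I$, then $\Psi(\sigma^X)-\Psi(\sigma)=O\big(\tau(\varepsilon+|\xi|)|\xi|\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrices $\hat G_*$, $\hat P_*$, $\hat Q_*$ are all at least $1$. In particular, $Y\mapsto X$ is $1$-Lipschitz. With $E=\hat G-\hat G_*$, we have
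\begin{equation}\label{expand}
\hat G^X-\hat G=Y+Y^{\mathsf T}+X^{\mathsf T}Y+EX+X^{\mathsf T}E+X^{\mathsf T}EX.
\end{equation}
This shows that $\sigma^X$ is a state and proves (1).

As a function of $\hat G$, the barrier $\Psi$ has first and second derivatives of size $O(1)$ near $\sigma_*$. Its gradient at $\sigma$ is
\[\hat G^{-1}-\hat P^{-1}+\hat Q^{-1}=\hat G_*^{-1}-\hat P_*^{-1}+\hat Q_*^{-1}+O(\varepsilon).\]
Since $(A_*)_{ii}=(\gamma_i-f_*)(\Gamma-\gamma_i)/(\Gamma-f_*)$, the main term is the diagonal matrix with entries $c_i$. Together with \eqref{expand}, this gives (2).

In (3), we have $\det(1+X)=1$ and $(1+X)^{-1}=1-X$. So $\det G$ does not change. Writing $H=A_*^{-1}$, we also get
\[\det(\hat G^X-fH)=\det\big(\hat P+f(HX+X^{\mathsf T}H-X^{\mathsf T}HX)\big).\]
By \eqref{ci}, $HX=O(\tau|\xi|)$. This matrix has zero diagonal, while $\hat P^{-1}$ is within $O(\varepsilon)$ of a diagonal matrix. Hence $\log\det P$ changes by $O(\tau(\varepsilon+|\xi|)|\xi|)$.

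Finally, $\hat G^X-\hat G=\eta e_1^{\mathsf T}+e_1\eta^{\mathsf T}$, where $\eta=\hat G\xi+\frac12\langle\hat G\xi,\xi\rangle e_1$. Therefore $\det Q$ is multiplied by
\[\big(1-\langle\hat Q^{-1}e_1,\eta\rangle\big)^2-\langle\hat Q^{-1}e_1,e_1\rangle\langle\hat Q^{-1}\eta,\eta\rangle.\]
Here $\eta=O(|\xi|)$, $\eta_1=O((\varepsilon+|\xi|)|\xi|)$, and
\[\hat Q^{-1}e_1=(1-\hat Q_*^{-1}E)^{-1}\hat Q_*^{-1}e_1=\frac{\gamma_1-f_*}{\Gamma-f_*}\big(e_1+O(\varepsilon)\big).\]
The last fraction is $O(\tau^2)$. So $\log\det Q$ changes by $O(\tau^2(\varepsilon+|\xi|)|\xi|)$.
\end{proof}

\subsection*{One step}

At \emph{stage} $k\ge0$, we use the scale $r_k(x)=T^{-k-2}d(x)$. A continuous field of states $\sigma=(G,f)$ on $U$ then defines the norms and ellipsoids
\[|\xi|_x=|A(x)^{1/2}\xi|/r_k(x),\qquad E(x,t)=\{y:|y-x|_x<t\}.\]
We call $\sigma$ \emph{regular at stage $k$} if $G$ is smooth, $\lambda_1(G)\le2f$, $A\ge2^{-k-1}$, and
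\begin{equation}\label{reg}
\Delta(\sigma(x),\sigma(y))\le|y-x|_x/T\quad\text{for }y\in E(x,T/M).
\end{equation}
The bound on $A$ gives $E(x,T/M)\subset B(x,d(x)/T)$. On this ellipsoid, all the norms $|\cdot|_y$ agree with $|\cdot|_x$ up to a factor $1+o(1)$. Thus we may choose coloured cells $E(c,6R)$ as in Section \ref{sec:notation}.

Given a Radon measure $\mu$ on $U$, we put $\beta=h^{-1}s\log(2T)$ and
\[\Theta(x)=\frac{\mu(E(x,T/M))}{r_k(x)^s}\exp\big(\beta\,[\Psi(\sigma(x))-nf(x)]\big).\]

\begin{lemma}\label{lem:step}
Let $\sigma$ be regular at stage $k$. Choose any family of cells whose centres $c$ satisfy $f(c)\le5$, and call these cells active. Then there is a diffeomorphism $\phi$ of $U$, equal to the identity outside the active cells, such that $|\phi(x)-x|_x=O(L)$ and
\[G^+=\phi^*G,\qquad f^+=\max\{f\circ\phi,\ \lambda_1(G^+)/2\}\]
define a field $\sigma^+$ that is regular at stage $k+1$. Its ellipsoids satisfy $E^+(x,T/M)\subset E(x,1)$. If every cell containing $\phi(x)$ is active, then
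\begin{equation}\label{mono}
\Theta^+(x)\le\Theta(\phi(x)).
\end{equation}
\end{lemma}

\begin{proof}
In an active cell with centre $c$, we take $\sigma_*=\sigma(c)$, rotate as before \eqref{free}, and use the coordinates $z=A_*^{1/2}(x-c)/r_k(c)$. The cell becomes $B(0,6R)$.

\emph{The concentration sets.} For $0\le l<m$, let
\[Z_l=\{x\in U:\mu(E(x,M^l))>M^{-\bar s}\mu(E(x,M^{l+1}))\},\qquad Z=\bigcup_lZ_l.\]
In the coordinates of a cell, take $4M^l$-separated points $x_j\in Z_l$ in a ball of radius $M^{l+1}/10$. The sets $E(x_j,M^l)$ are disjoint, and their union lies in each $E(x_j,M^{l+1})$. So there are at most $M^{\bar s}$ such points, and \eqref{thin} holds in every cell.

\emph{The map.} We let $\phi=\phi^1\circ\dots\circ\phi^N$, where $\phi^b$ is supported in the active cells of colour $b$. The maps are constructed in the order $b=N,\dots,1$. In cell coordinates, each will have derivative $1+O(\tau)$ and will move points by $O(L)$.

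In an active cell of colour $b$, the sets $\phi^{b+1}\circ\dots\circ\phi^N(Z_l)\cap B(0,2R)$ therefore still satisfy \eqref{thin}. Apply Lemma \ref{lem:shear} to them, with $\kappa=\kappa_b$ and with $I$ from \eqref{free}. Take a smooth cut-off $0\le\omega\le1$ that equals $1$ on $B(0,3R)$, is supported in $B(0,4R)$, and has $D^j\omega=O(R^{-j})$ for $j=1,2$. Define
\[W(z)=\omega(z)\psi(z_1),\qquad V_i=-h\omega u_i/c_i\quad(i\notin I),\qquad V_i=0\quad(i\in I),\]
and in this cell put
\[\phi^b=(\id+\hat G_*^{-1}V)\circ(\id+W).\]
By Lemma \ref{lem:shear}, \eqref{param} and \eqref{ci}, we have $V,W=O(L)$ and
\begin{equation}\label{sizes}
DV,\,D^2V=O(hM^2/\kappa_b)=O(\kappa_0/M),\qquad D(\hat G_*W),\,D^2(\hat G_*W)=O(\kappa_b).
\end{equation}
So $\phi^b$ is a diffeomorphism with the announced bounds.

\emph{The change of the barrier.} Put $\tilde\sigma=(G^+,f\circ\phi)$. Fix $x\in U$, and let $x^N=x$ and $x^{b-1}=\phi^b(x^b)$, so that $x^0=\phi(x)$. We pass from $\sigma(x^0)$ to $\tilde\sigma(x)$ by pulling back with $D\phi^1(x^1),\dots,D\phi^N(x^N)$, in this order. By \eqref{sizes}, Lemma \ref{lem:barrier}(1) and induction, the first $b$ of these operations produce a state with deviation $O(\kappa_b)$ from $\sigma(x^0)$.

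Suppose that $x^b$ lies in an active cell of colour $b$. By \eqref{reg}, $\sigma(x^0)$ has deviation $O(\kappa_0)$ from the reference state of that cell. Hence Lemma \ref{lem:barrier} applies to both factors of $\phi^b$, with $\varepsilon=O(\kappa_{b-1})$.

The outer factor acts first on the state, and has $Y=DV$. It changes $\Psi$ by
\[2\sum_ic_i\partial_iV_i+O(\kappa_{b-1}hM^2/\kappa_b)=-2h\,\omega\dv u+O(h/M).\]
Here we used $\nabla\omega\cdot u=O(\kappa_0)$, and the functions are evaluated at $z+W(z)$, where $z$ represents $x^b$.

The inner factor has $X=\omega\psi'e_1^{\mathsf T}+\psi(\nabla\omega)^{\mathsf T}$. By Lemma \ref{lem:barrier}(3), the first term changes $\Psi$ by $O(\tau\kappa_b^2)=O(\tau^3)=O(h/M)$. The second term changes $Y$, and hence $\Psi$, by a further $O(L/R)=O(h/M)$.

By Lemma \ref{lem:shear}(4), each colour thus increases $\Psi$ by at most $o(1)h$. Now suppose that $x\in Z$ and that all cells containing $\phi(x)$ are active. Choose a centre $c$ with $x\in E(c,R)$, say of colour $b$. Its cell is active, and $x^b$ belongs to one of the sets to which Lemma \ref{lem:shear} was applied. Moreover, $\omega=1$ at both $z$ and $z+W(z)$. So colour $b$ decreases $\Psi$ by at least $(2-o(1))h$. In summary, when all cells containing $\phi(x)$ are active,
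\begin{equation}\label{drift}
\Psi(\tilde\sigma(x))-\Psi(\sigma(\phi(x)))\le
\begin{cases}-h,&x\in Z,\\ o(1)h,&x\notin Z.\end{cases}
\end{equation}

\emph{Raising the floor, and regularity.} Let $|y-x|_x\le1$. The points $x^b$ and $y^b$ stay at distance $O(|y-x|_x)$ in the local norms. By \eqref{sizes}, the matrices $Y$ used for $x$ and for $y$ differ by $O(\tau|y-x|_x)$ in each pull-back. So \eqref{reg} and Lemma \ref{lem:barrier}(1) give
\begin{equation}\label{lip}
\Delta(\tilde\sigma(x),\tilde\sigma(y))=O(\tau|y-x|_x).
\end{equation}

Consider a point where $f^+>f\circ\phi$. There $\lambda_1(G^+-f^+)=f^+\ge1$. Since $\lambda_1(G^+)\le(2+O(\tau))f\circ\phi$, we have $\Delta(\tilde\sigma,\sigma^+)=O(\tau)$. While the floor is being raised, $\partial\Psi/\partial f=\operatorname{tr}P^{-1}\le n$. Hence raising it does not increase $\Psi-nf$.

If the floor is raised at $x$ or at $y$, then $\lambda_1(P)$ and $\lambda_1(G)$ are comparable at both points, for $\tilde\sigma$ as well as $\sigma^+$. The relative difference between $\lambda_1(G^+(x))$ and $\lambda_1(G^+(y))$ is at most the left side of \eqref{lip}. It follows that \eqref{lip} also holds for $\sigma^+$.

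Finally, $\Delta(\sigma(x),\sigma^+(x))=O(\tau)$. So $A^+\ge A/2$, and the new norm at $x$ agrees with $T|\cdot|_x$ up to a factor $1+o(1)$. This gives $E^+(x,T/M)\subset E(x,1)$ and, with \eqref{lip}, the regularity at stage $k+1$.

\emph{Proof of \eqref{mono}.} We have $E(x,L)\subset E(\phi(x),T/M)$ and $r_k(\phi(x))\le2Tr_{k+1}(x)$. If $x\in Z$, then \eqref{drift} yields
\[\Theta^+(x)\le(2T)^se^{-\beta h}\,\Theta(\phi(x))=\Theta(\phi(x)).\]
If $x\notin Z$, then $\mu(E(x,1))\le L^{-\bar s}\mu(E(x,L))$. By \eqref{drift} and \eqref{m},
\[\Theta^+(x)\le(2T)^{s+o(1)}L^{-\bar s}\,\Theta(\phi(x))\le M^{-1+o(1)}\Theta(\phi(x))\le\Theta(\phi(x)).\qedhere\]
\end{proof}

From now on, $M$ is fixed so large that all the above holds.

\begin{proof}[Proof of Proposition \ref{prop:level}]
Let $d'(x)=\dist(x,\Rn\setminus U')$. For each Whitney cube $D$ of $U$, cover $U'\cap D$ by balls $B(y_i,t_i)$ that meet $D$ and satisfy $\sum t_i^s\le C(n)\delta(\diam D)^s$. Let $\mu$ have mass $t_i^s$ at $y_i$, for all these balls. For small $\delta$,
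\begin{equation}\label{mu1}
\mu(B(x,d(x)/2))\le C(n)\delta\,d(x)^s\quad\text{for }x\in U.
\end{equation}
We also claim that, for small $\delta$ and every $k\ge0$,
\begin{equation}\label{mu2}
d'(y)>r_{k+1}(y)\ \Longrightarrow\ \mu(B(y,2t))\ge t^s\text{ for some }t\in[r_{k+1}(y),r_0(y)].
\end{equation}
Indeed, let $t=r_{k+1}(y)$. The chosen balls that meet $B(y,t)$ cover it, and their radii are at most $C(n,s)\delta^{1/s}d(y)\le r_0(y)$. If one of them has $t_i\ge t$, then \eqref{mu2} holds with $t_i$. Otherwise $\mu(B(y,2t))\ge\sum t_i^s\ge t^s$.

We start from $\sigma_0=(G,\lambda_1(G)/2)$. Here $P\ge G/2\ge1$ and $Q\ge\Gamma/2$, so $A\ge\frac12$ and $\Psi\le n\log4$. For $y\in E(x,T/M)$, the deviation between $\sigma_0(x)$ and $\sigma_0(y)$ is $O(|y-x|/d(x))=O(T^{-2}|y-x|_x)$. Thus $\sigma_0$ is regular at stage $0$.

Apply Lemma \ref{lem:step} repeatedly, to obtain $\phi_k$, $\sigma_k=(G_k,f_k)$, $E_k$ and $\Theta_k$. At stage $k$, we declare a cell active if $f_k\le5$ at its centre and $d'\le r_{k+1}$ throughout the cell. Then $G_k=g_k^*G$, where $g_k=\phi_0\circ\dots\circ\phi_{k-1}$. We prove by induction on $k$ that
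\begin{equation}\label{claim}
f_k(x)<4\ \Longrightarrow\ d'\le r_{k+1}\text{ on }E_k(x,T/(4M)).
\end{equation}
Together with \eqref{reg}, this implies that all cells of stage $k$ containing such a point $x$ are active.

Let $f_k(x)<4$, and put $x_k=x$ and $x_l=\phi_l(x_{l+1})$ for $l<k$. Then $f_l(x_l)<4$ for all $l\le k$. By the induction hypothesis and \eqref{mono}, $\Theta_l(x_l)\le\Theta_0(x_0)$. Using $\Psi>0$ and \eqref{mu1}, we obtain
\begin{equation}\label{mass}
\mu(E_l(x_l,T/M))\le C_1\delta\,r_l(x_l)^s\quad\text{for }0\le l\le k,
\end{equation}
where $C_1$ depends only on $n$ and $s$.

Suppose that $d'(y)>r_{k+1}(y)$ for some $y\in E_k(x,T/(4M))$. Take $t$ from \eqref{mu2}, and $l\le k$ with $r_{l+1}(y)\le t\le r_l(y)$. The inclusions
\[E_{j+1}(x_{j+1},T/M)\subset E_j(x_{j+1},1)\subset E_j(x_j,T/(4M))\]
show that $y\in E_l(x_l,T/(4M))$. Since $A\le\Gamma$ and $T/M$ is much larger than $\Gamma^{1/2}$, we get $B(y,2t)\subset E_l(x_l,T/M)$. Now \eqref{mu2} and \eqref{mass} give $(2T)^{-s}\le C_1\delta$. This is false for small $\delta$, so \eqref{claim} holds.

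The singular values of $Dg_k$ lie in $[\Gamma^{-1/2},\Gamma^{1/2}]$, because $1<G<\Gamma$ and $1<G_k<\Gamma$. Each $\phi_l$ moves $x$ by $O(2^lLT^{-l-2})d(x)$, so $|g_k(x)-x|\le d(x)/2$. Extended by the identity, the maps $g_k$ are therefore sense-preserving $\Gamma$-bi-Lipschitz homeomorphisms of $\Rn$. Let $g$ be the locally uniform limit of a subsequence.

Let $y\in U'$, and let $k$ be the least index with $d'(y)>r_{k+1}(y)$. This inequality holds in a neighbourhood of $y$, which therefore meets no active cell of stage $k$ or later. Thus $g=g_k$ near $y$. By \eqref{claim}, $4\le f_k(y)<G_k(y)<\Gamma$. If $k\ge1$, then \eqref{reg} gives
\[|DG_k(y)|\le\frac{\Gamma^{3/2}}{Tr_k(y)}\le\frac1{r_k(y)}\le\frac1{d'(y)}.\]
If $k=0$, then $|DG_0|\le1/d\le1/d'$. Hence $\frac12g^*G$ is admissible on $U'$.
\end{proof}

\section{Weights on the whole space}\label{sec:weights}

We first deal with large exponents $a$. It is essential that the threshold does not depend on $K$.

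\begin{lemma}\label{lem:small}
For $0<s<n$, there is $a_0=a_0(n,s)$ such that every weight with $\inf w=1$ that satisfies \eqref{C} for some $a\ge a_0$ is a quasiconformal Jacobian. The constants depend only on $n$, $s$ and $K$.
\end{lemma}

\begin{proof}
Take $\delta$ from Proposition \ref{prop:level} and $C_0$ from Lemma \ref{lem:chain}, and define $a_0$ by $2^{a_0n/2}=2C_0/\delta$. Let $k\ge1$ be the least integer with $2^k\ge K$, and put $\lambda=2^{kn/2}$. Then $K\lambda^{-a}\le(\delta/C_0)^k$. By \eqref{C}, the open set $\{w>\lambda^{j+1}\}$ is $(\delta/C_0)^k$-small in $\{w>\lambda^j\}$ for each $j\ge1$. Lemma \ref{lem:chain} gives open sets $V_0\supset V_1\supset\cdots$, each $\delta$-small in the preceding one, with $V_{jk}=\{w>\lambda^{j+1}\}$. Thus $w\approx2^{in/2}$ on $V_i\setminus V_{i+1}$, and $w\approx1$ outside $V_0$.

Let $F_0=\sqrt2\,\id$. Suppose that $F_i$ is bi-Lipschitz and smooth on $V_i$, and that $2^{-i}DF_i^{\mathsf T}DF_i$ is admissible on $V_i$. Apply Proposition \ref{prop:level} to this field and the pair $V_i\supset V_{i+1}$, and set $F_{i+1}=F_i\circ g$. Then $F_{i+1}$ has the same properties on $V_{i+1}$. The singular values of $DF_{i+1}$ are comparable to $2^{i/2}$ almost everywhere in $V_i$. Outside $V_i$, we have $F_{i+1}=F_i$, and so $DF_{i+1}=DF_i$ almost everywhere there.

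Consequently, the maps $F_i$ are uniformly quasiconformal, and $J_{F_i}\approx\min\{w,2^{in/2}\}$ with uniform constants. Lemma \ref{lem:limit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The weights $\max\{w,\varepsilon\}$ satisfy \eqref{A1} and \eqref{C} with the same constants. By Lemma \ref{lem:limit} and scaling, we may assume that $\inf w=1$. Take $q$ from \eqref{RH}, put
\[s'=\frac nq+s\Big(1-\frac1q\Big)<n,\]
and fix an integer $k$ with $ka(1-1/q)\ge a_0(n,s')$. We show by induction on $i$ that $w^{i/k}$ is a quasiconformal Jacobian for $i=0,\dots,k$.

Suppose that $J_F\approx w^\theta$, where $\theta=i/k<1$, and let $v=w^{1/k}\circ F^{-1}$. This is a weight with $\inf v=1$; it is locally integrable because $w^{\theta+1/k}\le w$. Given a ball $B'$, quasisymmetry provides a ball $B\supset F^{-1}(B')$ with $\diam F(B)\approx r_{B'}$. By \eqref{qs} and \eqref{A1}, $r_{B'}\approx r_Bw_B^{\theta/n}$. Since $v_{B'}\ge w_B^{1/k}$,
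\[\{y\in B':v(y)>\lambda v_{B'}\}\subset F(S),\quad\text{where }S=\{x\in B:w(x)>\lambda^kw_B\}.\]

By \eqref{C}, we can cover $S$ by disjoint dyadic cubes $Q_j$ that meet $B$, with side lengths $\ell_jr_B$ satisfying $\sum\ell_j^s\lesssim\lambda^{-ka}$. These cubes lie in a bounded multiple of $B$. Let $y_j$ be the mean of $(w/w_B)^\theta$ over $Q_j$. From \eqref{A1}, \eqref{RH} and \eqref{qs}, we get
\[y_j\gtrsim1,\qquad\sum_j\ell_j^ny_j^q\lesssim1,\qquad\diam F(Q_j)\lesssim\ell_jy_j^{1/n}r_{B'}.\]
H\"older's inequality now gives
\[\frac{\Hc^{s'}(F(S))}{r_{B'}^{s'}}\lesssim\sum_j\ell_j^{s'}y_j\le\Big(\sum_j\ell_j^ny_j^q\Big)^{1/q}\Big(\sum_j\ell_j^s\Big)^{1-1/q}\lesssim\lambda^{-ka(1-1/q)}.\]
The implicit constants depend on those of $F$, but the exponents do not. So Lemma \ref{lem:small} applies to $v$, and yields a quasiconformal map $F'$ with $J_{F'}\approx v$. Then $J_{F'\circ F}\approx w^{(i+1)/k}$. The number of steps, and the constants in each of them, depend only on $n$, $s$, $a$ and $K$.
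\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riesz}]
The potential $v$ is a weight. Fix a ball $B$ of radius $r$. Let $\mu_1$ be the restriction of $\mu$ to $2B$, and let $v_1$ be its potential. Then $v-v_1\le3^\alpha v_B$ on $B$, and $\mu(2B)\le(3r)^\alpha v_B$. With $p'=\max\{p,1\}<n/\alpha$, Minkowski's inequality gives $\int_Bv_1^{p'}\lesssim|B|v_B^{p'}$. So $v^p$ satisfies \eqref{A1}.

Let $s=(\alpha+n)/2$ and $\lambda\ge1$. By the $5r$-covering theorem, all $x\in B$ outside a set of $\Hc^s$-content at most $5^sr^s/\lambda$ satisfy
\[\mu_1(B(x,t))\le\lambda\mu(2B)(t/r)^s\quad\text{for all }t>0.\]
At these points, $v_1(x)=\alpha\int_0^\infty\mu_1(B(x,t))t^{-\alpha-1}\,dt\lesssim\lambda v_B$. So $v^p$ satisfies \eqref{C} with $a=1/p$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infty}]
Choose $\alpha<n$ greater than the dimension of $E$. There are balls $B(y_i,r_i)$ with $\sum r_i^\alpha<\infty$ that cover each point of $E$ infinitely often. The potential $v(x)=\sum r_i^\alpha|x-y_i|^{-\alpha}$ is then infinite on $E$. Take $F$ with $J_F\approx v$. By \eqref{qs},
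\[|F(y)-F(x)|\gtrsim|y-x|\,v_{B(x,|y-x|)}^{1/n}.\]
If $x\in E$, the last factor tends to infinity as $y\to x$, by lower semicontinuity.
\end{proof}

\section{Conformal densities}\label{sec:conf}

Let $\rho$ be a density on $\Bn$ satisfying \eqref{HI} and \eqref{R}. For $B=B(x,r)$ with $|x|\le1$ and $r\le2$, let $\rho_B$ be the infimum of $\rho$ over $B\cap\Bn$. Moving points radially inwards and using \eqref{R} and \eqref{HI}, we see that $\rho_B\approx\rho(y)$ whenever $|y-x|\lesssim r\lesssim d(y)$, and that
\begin{equation}\label{growth}
\rho(y)\lesssim\rho_B\max\{1,r/d(y)\}^b\quad\text{for }y\in B\cap\Bn.
\end{equation}
It follows that
\begin{equation}\label{drho}
d_\rho(x,y)\approx|x-y|\,\rho_{B(x,|x-y|)}.
\end{equation}
The lower bound holds because a curve from $x$ to $y$ has to leave $B(x,|x-y|)$. For the upper bound, integrate \eqref{growth} along a curve of length comparable to $|x-y|$ on which $d$ is at least a constant times the length to the nearer endpoint. As $b<1$, this also identifies $\partial_\rho\Bn$ with $S^{n-1}$, and \eqref{drho} holds on the closed ball.

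\begin{proof}[Proof of Theorem \ref{thm:ball}]
We first show that each of (1) and (2) implies
\begin{equation}\label{V}
\int_{B\cap\Bn}\rho^n\lesssim(r\rho_B)^n\quad\text{for }B=B(\zeta,r),\ \zeta\in S^{n-1},\ r\le2.
\end{equation}
Under (1), this follows from \eqref{VG}, since the $\rho$-diameter of $B\cap\Bn$ is $\lesssim r\rho_B$.

Assume (2), and let $t<n$ exceed the Assouad dimension. For $l\ge0$, let $X_l$ be a maximal $2^{-l}r$-separated subset of $2B\cap S^{n-1}$. For $\xi\in X_l$, put $D_l(\xi)=2^{-l}r\rho_{B(\xi,2^{-l}r)}$. By \eqref{HI}, the integral in \eqref{V} is $\lesssim\sum_l\sum_{\xi\in X_l}D_l(\xi)^n$. The $\rho$-distance from $\xi$ to the rest of $X_l$ is at least $D_l(\xi)$, and the $\rho$-diameter of $X_l$ is $\lesssim r\rho_B$. So the number of $\xi\in X_l$ with $D_l(\xi)\ge2^{-j}r\rho_B$ is $\lesssim2^{jt}$. Since $D_l(\xi)\lesssim2^{-l(1-b)}r\rho_B$ by \eqref{growth},
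\[\sum_{\xi\in X_l}D_l(\xi)^n\lesssim2^{-l(1-b)(n-t)}(r\rho_B)^n.\]
Summing over $l$ gives \eqref{V}.

Now assume \eqref{V}. Define $w=\rho^n$ in $\Bn$, put $w(x)=w(x/|x|^2)$ for $|x|>1$, and define $w$ on $S^{n-1}$ as the lower limit. Then $w\gtrsim\rho(0)^n$ everywhere, and $w\approx\rho(0)^n$ for $|x|\ge2$. Condition \eqref{A1} follows from \eqref{HI} for balls that are far from the sphere compared to their radius, and from \eqref{V} for the others. By \eqref{growth}, for every ball $B$ and all large $\lambda$, the set $\{x\in B:w(x)>\lambda w_B\}$ lies within distance $C\lambda^{-1/(nb)}r_B$ of the sphere. Hence \eqref{C} holds with $s=n-\frac12$ and $a=1/(2nb)$. Theorem \ref{thm:main} gives a quasiconformal $F$ with $J_F\approx w$. By \eqref{qs}, \eqref{A1} and \eqref{drho},
\[|F(x)-F(y)|\approx|x-y|\,w_{B(x,|x-y|)}^{1/n}\approx d_\rho(x,y)\quad\text{for }x,y\in\Bn.\]
This is (3).

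Finally, assume (3). The integral in \eqref{VG} is comparable to the volume of a set of diameter $\lesssim r$, which gives (1). Moreover, $\partial_\rho\Bn$ is bi-Lipschitz equivalent to $F(S^{n-1})$. This set is porous by quasisymmetry, and porous subsets of $\Rn$ have Assouad dimension less than $n$ \cite[Theorem 5.2]{Lu}. This gives (2).
\end{proof}

\section{Further examples, remarks, and questions}\label{sec:further}

\begin{ex}
The guiding example in \cite{KS} is $\rho(x)=d(x)^\beta$ with $-1<\beta<0$. On $\Bn$, its boundary has Assouad dimension $(n-1)/(1+\beta)$. By Theorem \ref{thm:ball}, it comes from a quasiconformal map exactly when $\beta>-1/n$. The theorem also allows the growth exponent to depend on the point and on the scale, as it does in the multifractal examples of \cite[Section 6]{KS}.
\end{ex}

\begin{ex}
Let $E$ be the union of all spheres with rational centres and radii, or any other set of Hausdorff dimension less than $n$. Let $F$ be given by Corollary \ref{cor:infty}. Then $F^{-1}$ has derivative zero at every point of $F(E)$, so it is constant along every rectifiable curve in $F(E)$. Hence $F(E)$ contains no nonconstant rectifiable curve.
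\end{ex}

\begin{rems}
\textit{a)} The proof of Theorem \ref{thm:riesz} also applies to the maximal function
\[M_\alpha\mu(x)=\sup_{B\ni x}\mu(B)r_B^{-\alpha},\]
because $M_\alpha\mu_1\le2^\alpha v_1$. So $(M_\alpha\mu)^p$ is a quasiconformal Jacobian for $0<\alpha<n$ and $0<p<n/\alpha$, unless it is identically $0$ or $\infty$. For $\alpha=n$ and $0<p<1$, these functions are, up to comparability, all the $A_1$ weights \cite{CR}. In this scale, Bishop's phenomenon therefore occurs only at the endpoint.\\
\textit{b)} In the proof of Theorem \ref{thm:riesz}, the restriction on $p$ was used only for \eqref{A1}. Thus any positive power of a Riesz potential that is an $A_1$ weight is a quasiconformal Jacobian.\\
\textit{c)} Our results do not characterise quasiconformal Jacobians. They concern expansion only, and say nothing about weights that vanish, such as those in \cite{Se,La}.
\end{rems}

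The gap $n-s$ entered the construction through \eqref{m} and Lemma \ref{lem:shear}. It is natural to ask how small a gap is enough.

\begin{q}
For which gauge functions between $r^s$, $s<n$, and $r^n$ does Theorem \ref{thm:main} remain true, if \eqref{C} is imposed for the corresponding content after scaling $B$ to unit size?
\end{q}

\end{document}
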